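# Nearly cubic lower bounds for arithmetic formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit polynomial, in at most $n$ variables and of total degree at most $n$, whose arithmetic formula size is $\Theta(n^3/\log^2 n)$. This holds over every field, with no restriction on depth or constants, and with divisions allowed. The same polynomial requires $\Theta(n^{5/2}/\log^2 n)$ variable occurrences in an algebraic branching program or a determinantal representation, although it has circuits of size $O(n\log n)$. The best previous lower bounds in this regime were quadratic in all three models. The proof counts linearly independent functions; for determinants, it shares ingredients with the kernel-equation method of Sheshadri and of Kumar and Volk, which counts solutions.

## 1. Introduction

### 1.1 The problem

Fix any field $\mathbb F$. We study three complexity measures.

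- A *formula* is a binary tree with leaves labelled by variables or constants and gates $+,-,\times,\div$, in which no divisor is identically zero. Let $L(f)$ be the least number of variable leaves in a formula for $f$.
- An *algebraic branching program* (ABP) is a directed acyclic graph, not necessarily layered, with edges labelled by affine forms. It computes the sum, over source–sink paths, of the product of the labels. Let $\mathrm{ABP}(f)$ be the least total number of variable occurrences in the labels of an ABP for $f$. When each edge carries one variable or a constant, this is a lower bound on the number of edges.
- Let $\rho(f)$ be the least value of $\sum_v\operatorname{rank}M_v$ over all representations $f=\det(M_0+\sum_v vM_v)$. Here $v$ runs over the variables, and the matrices have entries in $\mathbb F$ and any order. This is a lower bound on the number of variable occurrences in the matrix.

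Lower bounds can be inflated by raising the degree. As in [KV26], we therefore take the benchmark to be explicit polynomials with $n$ variables and total degree at most $n$. Proving a superquadratic formula lower bound for such a polynomial has been open since Kalorkoti's work in 1985. For Boolean De Morgan formulas, by contrast, Andreev's function is known to need size $n^{3-o(1)}$ [And87, Hås98].

### 1.2 Previous results

**Formulas.** Kalorkoti [Kal85] adapted Nechiporuk's method [Nec66] using transcendence degree. This method gives $\Omega(n^2/\log n)$ for a multilinear polynomial and cannot give more than $O(n^2)$ for any polynomial. Chatterjee, Kumar, She and Volk [CKSV22] proved $\Omega(n^2)$ for an elementary symmetric polynomial. The recent $\Omega(m^4/\log m)$ bound for the $m\times m$ permanent [OAI26a, Per26] is $\Omega(n^2/\log n)$ in its $n=m^2$ variables.

**ABPs and determinants.** Nechiporuk-type arguments give $\widetilde\Omega(n^{3/2})$ variable occurrences for multilinear polynomials; see [KW93], [CKSV22, §1.4] and [HJ25]. Layered ABPs for $\sum_i x_i^n$ need $\Omega(n^2)$ vertices [CKSV22]. Sheshadri [She26a] and Kumar and Volk [KV26] proved that determinantal representations of this polynomial over $\mathbb C$ have order $\Omega(n^2)$. Their method gives $\Omega(nD)$ for smooth forms of degree $D$, and it cannot exceed $O(nD)$ [She26b]. The cubic bound for the permanent [OAI26b] also has order $nD$.

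To our knowledge, all previous explicit lower bounds on $L$, $\mathrm{ABP}$ and $\rho$ were thus $O(n^2+nD)$ for $n$ variables and total degree $D$.

### 1.3 New results

For integers $k,b,d\ge1$, take variables $x_{ij}$ for $i\in[k]$, $j\in[b]$, and $y_S$ for $S\subseteq[k]$. Define

$$
A_{k,b,d}=\sum_{S\subseteq[k]}y_S\prod_{i\in S}\sigma_i,\qquad \sigma_i=\sum_{j=1}^b x_{ij}^{\,d}.
$$

This is an arithmetic version of Andreev's function, with power sums in place of parities. It has $2^k+kb$ variables and degree $kd+1$, and its coefficients are $0$ or $1$.

**Theorem 1.** Let $A=A_{k,b,d}$ and $N=2^k$. Over every field:

1. If $k\ge12$, then $e^{-8}\,bdN\le L(A)\le 2\,bdN$.
2. $bd(\sqrt N-1)\le\rho(A)\le \mathrm{ABP}(A)\le 3\,bd\sqrt N+N$.

**Theorem 2.** For all large $n$ and all $D\ge\log_2 n$, there is an explicit polynomial $F_{n,D}$, in at most $n$ variables and of total degree at most $D$, such that over every field

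$$
L(F_{n,D})=\Theta\!\left(\frac{n^2D}{\log^2 n}\right),\qquad
\rho(F_{n,D}),\ \mathrm{ABP}(F_{n,D})=\Theta\!\left(\frac{n^{3/2}D}{\log^2 n}\right).
$$

It has arithmetic circuits of size $O(n\log D)$.

Taking $D=n$ gives the bounds in the abstract. The formula bound is superquadratic as soon as $D=\omega(\log^2 n)$. A fan-in-two circuit of depth $\Delta$ unfolds into a formula with at most $2^\Delta$ leaves, so every such circuit for $F_{n,n}$ has depth at least $(3-o(1))\log_2 n$. Section 6 extends the lower bounds to border complexity.

**Scope.** For $D=n$ the hard polynomial is not multilinear. Its individual degrees sum to $\Theta(n^2/\log n)$, and the formula bound exceeds this trivial bound by a factor $\Theta(n/\log n)$. We do not improve the bounds for multilinear polynomials, for the number of vertices of an ABP, or for the order of a determinantal representation.

### 1.4 The idea and its sources

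The argument of [KV26] has three steps.

1. Jacobi's formula expresses all first derivatives of $\det M$ through one auxiliary object, the adjugate. At smooth points of $\det M=0$, the adjugate is proportional to $vu^{\mathsf T}$, where $Mv=0$ and $u^{\mathsf T}M=0$.
2. These left and right equations are linear in each group of unknowns separately. This makes a multihomogeneous Bézout count small.
3. The $d$-th powers in a power sum force the count to be about $d^{\,\#\text{variables}}$.

We share with this scheme the power sums and, for determinants, Jacobi's formula. In that case we use similar left and right equations as rewriting rules, to bound the dimension of the span of the derivatives multiplied by a box of monomials. A solution count on $k$ variables sees only about $k$ derivatives. The dimension count sees $2^k$ of them and still retains the factor $d$. We can therefore use blocks of $k\approx\log n$ variables and add the bounds over the blocks, as in [Nec66, Kal85].

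The resulting measure is a blockwise, box-shaped variant of Kayal's shifted partial derivatives [Kay12]. For formulas, we first cut the tree into pieces, in the style of Brent [Bre74], and then use one auxiliary coordinate $u_p$ per piece. The proofs below use only standard algebra.

## 2. The measure

Split the variables into a *block* $X=\{x_1,\dots,x_k\}$ and a nonempty remainder $Z$. Put $K=\mathbb F(Z)$, which is an infinite field. For $K$-subspaces $U,V$ of $K(X)$, write $UV$ for the $K$-span of all products $uv$ with $u\in U$ and $v\in V$. For a rational function $f$, define

$$
\mathcal B_d=\operatorname{span}_K\{x^\alpha:\alpha\in\{0,\dots,d-1\}^k\},\qquad
\partial_Zf=\operatorname{span}_K\{\partial f/\partial z:z\in Z\},
$$

$$
\mu_{X,d}(f)=d^{-k}\dim_K(\mathcal B_d\cdot\partial_Zf).
$$

The derivatives are formal and are taken in the variables *outside* the block. The shifts use the variables *inside* it.

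**Lemma 3.** For each block $X_j=\{x_{1j},\dots,x_{kj}\}$, we have $\mu_{X_j,d}(A_{k,b,d})\ge 2^k$.

*Proof.* Write $x_i=x_{ij}$. Then $\sigma_i=x_i^d+c_i$ with $c_i\in K$, and

$$
x^\alpha\,\frac{\partial A_{k,b,d}}{\partial y_S}=x^\alpha\prod_{i\in S}(x_i^d+c_i).
$$

In any monomial order, the leading monomial of this polynomial is $x^{\alpha+d\mathbf 1_S}$. Division by $d$ with remainder recovers $S$ and $\alpha\in\{0,\dots,d-1\}^k$ from the exponent. So these $2^kd^k$ polynomials have distinct leading monomials, and they are linearly independent over $K$. ∎

## 3. Determinants and branching programs

The following lemma is loosely analogous to the multihomogeneous Bézout theorem.

**Lemma 4.** Let $K$ be a field, let $t_1,\dots,t_k$ be indeterminates, and let $c:[r]\to[k]$ be a colouring. Let $T=\operatorname{diag}(t_{c(1)},\dots,t_{c(r)})$, let $C\in K^{r\times r}$, and put $G=(T-C)^{-1}$. Let $W$ be the $K$-span of $1$ and the entries of $G$. Then

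$$
\dim_K\operatorname{span}\{t^\alpha w:\ \alpha\in\{0,\dots,d-1\}^k,\ w\in W\}
\le d^k\left(1+\frac rd+\frac{r^2}{d^2}\right).
$$

*Proof.* **Step 1: reduce to generic $C$.** The polynomial $\det(T-C)$ is nonzero for every $C$, because its top-degree term is $\prod_p t_{c(p)}$. Multiplying by it, we see that the dimension in question is the rank of the coefficient matrix of the polynomials

$$
t^\alpha\det(T-C),\qquad t^\alpha\operatorname{adj}(T-C)_{pq}.
$$

Rank is unchanged by field extension, so we may assume that $K$ is algebraically closed. The entries of the coefficient matrix are polynomials in the entries of $C$. Hence the claimed bound is a Zariski-closed condition on $C$, and it suffices to prove it on a nonempty Zariski-open set.

We may therefore assume that, for each colour $i$, the principal submatrix of $C$ on $c^{-1}(i)$ has distinct eigenvalues. Conjugation by an invertible matrix over $K$ that is block diagonal with respect to the colours fixes $T$ and preserves $W$. So we may also assume that each of these submatrices is diagonal. That is,

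$$
C_{pq}=0\ \text{ and }\ C_{pp}\ne C_{qq}\qquad\text{whenever }p\ne q,\ c(p)=c(q).
$$

**Step 2: choose generators.** The equations $(T-C)G=I$ and $G(T-C)=I$ say that

$$
t_{c(p)}G_{pq}=\delta_{pq}+(CG)_{pq},\qquad
t_{c(q)}G_{pq}=\delta_{pq}+(GC)_{pq}. \tag{1}
$$

Call an entry $G_{pq}$ *mixed* if $c(p)\ne c(q)$. If $p\neq q$ and $c(p)=c(q)$, subtracting the two equations gives

$$
(C_{pp}-C_{qq})\,G_{pq}=\sum_{s:\,c(s)\ne c(p)}\bigl(G_{ps}C_{sq}-C_{ps}G_{sq}\bigr).
$$

Thus $G_{pq}$ is a $K$-linear combination of mixed entries. So $W$ is spanned by $1$, the diagonal entries and the mixed entries.

Assign a set of colours to each of these generators:

$$
\Gamma(1)=\varnothing,\qquad \Gamma(G_{pp})=\{c(p)\},\qquad
\Gamma(G_{pq})=\{c(p),c(q)\}\ \text{ for mixed }G_{pq}.
$$

By (1), we have $t_ig\in W$ for every generator $g$ and every $i\in\Gamma(g)$.

**Step 3: rewrite.** For a generator $g$ and $\alpha\in\{0,\dots,d-1\}^k$, call $t^\alpha g$ *reduced* if $\alpha_i=0$ for all $i\in\Gamma(g)$. We show by induction on $|\alpha|$ that $t^\alpha W$ lies in the span of the reduced elements.

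It suffices to consider $t^\alpha g$ for a generator $g$. If it is not reduced, choose $i\in\Gamma(g)$ with $\alpha_i>0$. Then

$$
t^\alpha g=t^{\alpha-\mathbf e_i}(t_ig)\in t^{\alpha-\mathbf e_i}W,
$$

and the induction hypothesis applies.

A generator $g$ contributes $d^{k-|\Gamma(g)|}$ reduced elements. The total is at most $d^k+rd^{k-1}+r^2d^{k-2}$. ∎

**Proposition 5.** Let $f=\det M\ne0$, where $M=M_0+\sum_v vM_v$, and let $r=\sum_{x\in X}\operatorname{rank}M_x$. Then

$$
\mu_{X,d}(f)\le(1+r/d)^2.
$$

*Proof.* By Jacobi's formula, $\partial f/\partial z=f\cdot\operatorname{tr}(M^{-1}M_z)$. Hence $\partial_Zf\subseteq fE$, where $E$ is the $K$-span of the entries of $M^{-1}$.

Since $K$ is infinite, there is $a\in K^k$ such that $H=M|_{X=a}$ is invertible over $K$. Put $t_i=1/(x_i-a_i)$. These elements are algebraically independent over $K$.

Factor $M_{x_i}=U_iV_i$ with inner dimension $\operatorname{rank}M_{x_i}$, and concatenate the factors into matrices $U$ and $V$. This gives

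$$
M=H+UT^{-1}V,
$$

where $T$ is the $r\times r$ diagonal matrix in which $t_i$ appears $\operatorname{rank}M_{x_i}$ times. Set $C=-VH^{-1}U$ and $G=(T-C)^{-1}$. The Woodbury identity gives

$$
M^{-1}=H^{-1}-H^{-1}UGVH^{-1}.
$$

Indeed, $M$ times the right side is $I+UT^{-1}(I-TG+CG)VH^{-1}=I$. Therefore $E\subseteq W$, with $W$ as in Lemma 4.

The space $\mathcal B_d$ is also spanned by the products $(x-a)^\alpha$ with $\alpha\in\{0,\dots,d-1\}^k$. Consequently

$$
\mathcal B_d=\prod_{i=1}^k(x_i-a_i)^{d-1}\cdot
\operatorname{span}_K\{t^\alpha:\alpha\in\{0,\dots,d-1\}^k\}.
$$

Multiplication by a nonzero rational function preserves dimension. Lemma 4 now gives $\mu_{X,d}(f)\le1+r/d+r^2/d^2\le(1+r/d)^2$. ∎

We also need the standard conversion of a branching program to a determinant, which goes back to Valiant [Val79].

**Lemma 6.** $\rho(f)\le\mathrm{ABP}(f)$.

*Proof.* Let $\Lambda$ be the weighted adjacency matrix of an ABP for $f$, with source $s$ and sink $s'$. The graph is acyclic, so $\det(I-\Lambda)=1$ and $f=((I-\Lambda)^{-1})_{ss'}$. Taking a Schur complement gives

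$$
f=\det\begin{pmatrix}I-\Lambda&\mathbf e_{s'}\\-\mathbf e_s^{\mathsf T}&0\end{pmatrix}.
$$

The rank of the coefficient matrix of a variable is at most its number of nonzero entries. That number is at most the number of occurrences of the variable in the ABP. ∎

## 4. Formulas

For formulas, the measure is at most linear in $r/d$.

**Proposition 7.** Suppose $f$ is computed by a formula, possibly with divisions, that has $r$ leaves labelled by variables of $X$. Then

$$
\mu_{X,d}(f)\le e^8\max\{1,\,r/d\}.
$$

*Proof.* **Step 1: cut the formula into pieces.** Give weight $1$ to each leaf labelled from $X$, and weight $0$ to the other leaves. The weight of a subtree is the sum of the weights of its leaves.

While the tree has weight at least $2d$, choose an inclusion-minimal subtree of weight at least $2d$. Remove it and call it the next *piece*, say piece $p$. In its place put a leaf of weight $d$, labelled by a new *placeholder* variable $h_p$. When the process stops, the remaining tree is the last piece. Number the pieces $1,\dots,\tau$ in this order.

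Every leaf has weight at most $d$, so the root of a chosen subtree is a gate. By minimality, the subtrees at its two children have weight less than $2d$. Thus every piece has weight less than $4d$. If piece $p$ has $w_{p,i}$ leaves labelled $x_i$ and $\eta_p$ placeholder leaves, then

$$
\eta_p+\frac1d\sum_{i=1}^k w_{p,i}<4. \tag{2}
$$

Each removal lowers the total weight by at least $d$ and leaves a total weight of at least $d$. So if $\tau>1$, then $d\le r-(\tau-1)d$. Hence

$$
\tau\le\max\{1,r/d\}. \tag{3}
$$

**Step 2: write one equation per piece.** Let $g_p$ be the rational function computed in the original formula at the root of piece $p$. Thus $g_\tau=f$. A bar will denote the substitution $h_q\mapsto g_q$ for all $q$. Piece $p$ contains only placeholders $h_q$ with $q<p$, each at most once.

Assign a pair $(P,Q)$ of polynomials in $X$, $Z$ and the placeholders to every node of a piece. A leaf with label $\ell$ gets $(\ell,1)$. A gate whose children have pairs $(P',Q')$ and $(P'',Q'')$ gets

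$$
(P'Q''\pm P''Q',\ Q'Q''),\qquad (P'P'',\ Q'Q''),\qquad (P'Q'',\ Q'P'')
$$

for $\pm$, $\times$ and $\div$ respectively.

By induction, $\overline Q\ne0$ and the node computes $\overline P/\overline Q$ in the original formula. At a division gate, this uses the fact that the divisor is nonzero. Also by induction, the degrees of $P$ and $Q$ in any variable are at most the number of leaves with that label below the node, within the piece.

Let $(P_p,Q_p)$ be the pair at the root of piece $p$. Then

$$
g_p=\overline{P_p}\,/\,\overline{Q_p}. \tag{4}
$$

**Step 3: express all derivatives through one vector.** For a variable or placeholder $v$, put

$$
\Phi_{p,v}=Q_p\frac{\partial P_p}{\partial v}-P_p\frac{\partial Q_p}{\partial v}.
$$

Differentiate (4) with respect to $z\in Z$. The chain rule gives

$$
\overline{Q_p}^{\,2}\,\frac{\partial g_p}{\partial z}
-\sum_{q<p}\overline{\Phi_{p,h_q}}\,\frac{\partial g_q}{\partial z}
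=\overline{\Phi_{p,z}}\qquad(p=1,\dots,\tau).
$$

This is a linear system for the derivatives $\partial g_p/\partial z$. Its matrix $J$ is triangular with nonzero diagonal, and $J$ does not depend on $z$. Let $u\in K(X)^\tau$ solve $u^{\mathsf T}J=\mathbf e_\tau^{\mathsf T}$. This vector resembles the left kernel vector in [KV26]. We obtain

$$
\frac{\partial f}{\partial z}=\sum_{p=1}^\tau u_p\,\overline{\Phi_{p,z}}
\qquad\text{for every }z\in Z. \tag{5}
$$

**Step 4: count.** View $\Phi_{p,z}$ as a polynomial over $K$ in $X$ and the $\eta_p$ placeholders of piece $p$. It has degree at most $2w_{p,i}$ in $x_i$, and degree at most $2$ in each placeholder. By (5), the space $\mathcal B_d\cdot\partial_Zf$ lies in the $K$-span of the functions

$$
u_p\,x^\beta\prod_{q:\ h_q\text{ occurs in piece }p}g_q^{\gamma_q},
\qquad p\in[\tau],\quad 0\le\beta_i<d+2w_{p,i},\quad \gamma_q\in\{0,1,2\}.
$$

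Counting these functions and dividing by $d^k$ gives

$$
\mu_{X,d}(f)\le\sum_{p=1}^\tau 3^{\eta_p}\prod_{i=1}^k\Bigl(1+\frac{2w_{p,i}}d\Bigr)
\le\sum_{p=1}^\tau\exp\Bigl(2\eta_p+\frac2d\sum_{i=1}^k w_{p,i}\Bigr)
\le e^8\tau,
$$

where the last step uses (2). Now apply (3). ∎

## 5. Proofs of the main theorems

### Proof of Theorem 1

**Lower bounds.** The blocks $X_1,\dots,X_b$ of Lemma 3 are disjoint.

Take any formula for $A$, and let $r_j$ be its number of leaves labelled from $X_j$. Lemma 3 and Proposition 7 give

$$
N\le e^8\max\{1,r_j/d\}.
$$

For $k\ge12$ we have $N\ge4096>e^8$, so $r_j\ge e^{-8}dN$. Summing over $j$ gives $L(A)\ge e^{-8}bdN$.

Next take any determinantal representation of $A$, and let $r_j=\sum_{x\in X_j}\operatorname{rank}M_x$. Lemma 3 and Proposition 5 give $N\le(1+r_j/d)^2$, so $r_j\ge d(\sqrt N-1)$. Summing over $j$ and using Lemma 6 gives

$$
bd(\sqrt N-1)\le\rho(A)\le\mathrm{ABP}(A).
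$$

**Formula upper bound.** Each $\sigma_i$ has a formula with $bd$ leaves. Split the sum defining $A$ according to whether $k\in S$. This gives $A=A'+\sigma_kA''$, where $A'$ and $A''$ have the same form as $A$ with $k-1$ in place of $k$. The leaf count satisfies $\ell_k=2\ell_{k-1}+bd$ and $\ell_0=1$. Hence $\ell_k=N+(N-1)bd\le2bdN$.

**ABP upper bound.** Each $\sigma_i$ is computed by $b$ parallel paths of length $d$. Put $k'=\lfloor k/2\rfloor$ and grow a complete binary tree of depth $k'$ from the source. Join each node at depth $i-1$ to one child by an edge labelled $1$, and to the other child by a copy of the ABP for $\sigma_i$. The leaves of this tree compute the products $\prod_{i\in S'}\sigma_i$ for $S'\subseteq[k']$.

Build a reversed tree into the sink in the same way, for the subsets $S''\subseteq[k]\setminus[k']$. Join leaf $S'$ to leaf $S''$ by an edge labelled $y_{S'\cup S''}$. The resulting ABP computes $A$, and its number of variable occurrences is

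$$
bd\,(2^{k'}+2^{k-k'}-2)+N\le3bd\sqrt N+N.\qquad∎
$$

### Proof of Theorem 2

Let $F_{n,D}=A_{k,b,d}$ with

$$
k=\lfloor\log_2n\rfloor-1,\qquad
b=\Bigl\lfloor\frac n{2k}\Bigr\rfloor,\qquad
d=\Bigl\lfloor\frac{D-1}k\Bigr\rfloor\ge1.
$$

It has $2^k+kb\le n$ variables and degree $kd+1\le D$. We have $N=\Theta(n)$, $b=\Theta(n/\log n)$ and $d=\Theta(D/\log n)$. Theorem 1 now gives the stated values of $L$, $\rho$ and $\mathrm{ABP}$.

A circuit computes all the $\sigma_i$ with $O(kb\log(2d))$ gates, by repeated squaring. The recursion $A=A'+\sigma_kA''$ then uses $O(N)$ more gates. The total is $O(n\log D)$. ∎

## 6. Two extensions

### Border complexity

Say that $f_\varepsilon$ *approximates* $A$ if $f_\varepsilon=A+\varepsilon P/Q$, where $P$ and $Q$ are polynomials over $\mathbb F$ in $\varepsilon$ and the variables, and $Q|_{\varepsilon=0}\ne0$.

**Corollary 8.** The lower bounds of Theorem 1 hold over $\mathbb F(\varepsilon)$ for every $f_\varepsilon$ that approximates $A$.

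*Proof.* Fix a block $X_j$. Suppose the functions $x^\alpha\,\partial f_\varepsilon/\partial y_S$, for $\alpha\in\{0,\dots,d-1\}^k$ and $S\subseteq[k]$, satisfy a nontrivial linear relation over $\mathbb F(\varepsilon,Z)$. Scale it so that its coefficients lie in $\mathbb F[\varepsilon,Z]$ and are not all divisible by $\varepsilon$. Setting $\varepsilon=0$ then contradicts the independence shown in the proof of Lemma 3.

Hence $\mu_{X_j,d}(f_\varepsilon)\ge N$. Apply Propositions 5 and 7 over the field $\mathbb F(\varepsilon)$, and sum over $j$ as in Section 5. ∎

### Lifting Kalorkoti's bound

The gain of a factor $d$ is not special to $A$. Write a polynomial as $f=\sum_\gamma c_\gamma(Z)x^\gamma$. Kalorkoti's measure $\operatorname{td}_X(f)$ is the transcendence degree of the coefficients $c_\gamma$ over $\mathbb F$. Let $f^{[d]}$ be obtained from $f$ by replacing every variable by its $d$-th power.

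**Corollary 9.** Let $\mathbb F$ have characteristic zero, let $f\ne0$, and let $X_1,\dots,X_b$ be disjoint nonempty proper subsets of the variables. Then

$$
L(f^{[d]})\ge d\sum_{j=1}^b\bigl(e^{-8}\operatorname{td}_{X_j}(f)-1\bigr),\qquad
\rho(f^{[d]})\ge d\sum_{j=1}^b\Bigl(\sqrt{\operatorname{td}_{X_j}(f)}-1\Bigr).
$$

*Proof.* Fix a block $X=\{x_1,\dots,x_k\}$. The substitution $z\mapsto z^d$ is injective on $\mathbb F[Z]$, so it preserves transcendence degree. The dimension of $\partial_Zf^{[d]}$ over $K$ is the rank of the Jacobian matrix of the polynomials $c_\gamma^{[d]}$. By the Jacobian criterion, this rank is $\operatorname{td}_X(f)$.

The space $\partial_Zf^{[d]}$ lies in $K[x_1^d,\dots,x_k^d]$. The ring $K[X]$ is a free module over this subring, with basis the $d^k$ monomials that span $\mathcal B_d$. Hence $\mu_{X,d}(f^{[d]})=\operatorname{td}_X(f)$. Apply Propositions 5 and 7, and sum over the blocks. ∎
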